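\documentclass[10pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\zz}{{\bf z}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\re}{Re}

\title{Odd zeta values and powers of $\pi$ \\ in intervals of bounded ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $C$ such that every interval $(s,Cs]$ with $s\geq 1$ contains an odd integer $k$ for which $\zeta(k)/\pi^k$ is irrational. More generally, for a fixed number field, every such interval with a suitable $C$ contains a $k$ for which $\zeta(k)$ is not a Laurent polynomial in $\pi$ of degree $O(k)$ over this field. The same holds for the $L$-series of any non-zero periodic function with algebraic values. As special cases we obtain results on non-critical Dirichlet $L$-values and on Dedekind zeta values of imaginary quadratic fields at odd integers.

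\smallskip
\noindent\textbf{2020 Mathematics Subject Classification:} 11J72, 11J85, 11M06.
\end{abstract}

\section{Introduction}

In this paper we locate odd integers $k$ for which $\zeta(k)$ is not a rational multiple of $\pi^k$. For $k\geq 2$ and a periodic function $f$ on the positive integers we write
\[
\zeta(k)=\sum_{m\geq 1}\frac{1}{m^k}\,,\qquad L(k,f)=\sum_{m\geq 1}\frac{f(m)}{m^k}\,.
\]
Euler proved that for even $k$
\begin{equation}\label{eq:euler}
\zeta(k)\in\Q\,\pi^k\,.
\end{equation}
The numbers $\pi,\zeta(3),\zeta(5),\dots$ are conjectured to be algebraically independent, and therefore \eqref{eq:euler} should fail for every odd $k$.

Much work has been done on the irrationality of odd zeta values. Ap\'ery \cite{A} proved that $\zeta(3)$ is irrational, and a proof for $\zeta(5)$ was recently posted by Fauzan (see \cite{FLSZ}). Ball and Rivoal \cite{BR} showed that infinitely many odd zeta values are linearly independent over $\Q$. Better bounds for the number of irrational or linearly independent values were obtained in \cite{FSZ,LY,F2,FLSZ}, and Dirichlet $L$-values were treated in \cite{RZ,F1}. Concerning the location of the irrational values, Zudilin \cite{Z} proved that for every odd $s\geq1$
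\begin{equation}\label{eq:zudilin}
\text{one of }\ \zeta(s+2),\,\zeta(s+4),\,\dots,\,\zeta(8s-1)\ \text{ is irrational.}
\end{equation}
Since $\pi$ is transcendental, all of these statements on zeta values would also be true if \eqref{eq:euler} held for every $k$.

We will prove an analogue of \eqref{eq:zudilin} for the quotients by powers of $\pi$. By Corollary \ref{cor:zeta} there is an absolute constant $C$ such that for every $s\geq 1$
\begin{equation}\label{eq:intro}
\frac{\zeta(k)}{\pi^k}\notin\Q\qquad\text{for some odd } k \text{ with } s<k\leq Cs\,.
\end{equation}
The exponent of $\pi$ plays no special role here. Our main result, Theorem \ref{thm:main}, states that for any non-zero periodic $f$ with values in a number field $K$, and for any $A\geq1$, we have
\[
L(k,f)\notin\sum_{|j|\leq Ak}K\pi^j\qquad\text{for some } k \text{ with } s<k\leq Cs\,,
\]
where now $C$ depends only on $f$, $A$ and the degree of $K$. For example this gives the analogue of \eqref{eq:intro} for the numbers
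\[
\frac{1}{\pi^k}\Big(1-\frac1{3^k}+\frac1{5^k}-\cdots\Big)\quad(k\text{ even})\qquad\text{and}\qquad \sum_{(m,m')\in\Z^2\setminus\{0\}}\frac{1}{(m^2+m'^2)^k}\quad(k\text{ odd})\,.
\]

The proof uses an auxiliary function which is found by the box principle. Its construction owes two ideas to earlier work. Non-explicit linear forms in zeta values, with denominators of the small size given in Lemma \ref{lem:denom}, were introduced by Fischler \cite{F2}. Sums indexed by the divisors of a product of primes were used by Fischler, Sprang and Zudilin \cite{FSZ} to eliminate unwanted zeta values, whereas for us they supply additional unknowns. We integrate the auxiliary function between consecutive multiples of $2\pi i$, and the main point (Proposition \ref{prop:nonzero}) is that a number of such paths which is independent of $s$ already produces a non-zero integral. If all the $L$-values in the interval were Laurent polynomials in $\pi$ of small degree, these integrals would contradict Gelfond's criterion.

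\section{Linear forms in $L$-values}\label{sec:forms}

\subsection{Notations}\label{sec:not}

We write $\N=\{1,2,\dots\}$ and $\xi=2\pi i$. Number fields are regarded as subfields of $\CC$, and the house of an algebraic number is the largest absolute value of its conjugates.

In Sections \ref{sec:forms} and \ref{sec:exp} we fix a non-zero function $g$ on $\N$ of period $q$, whose values are integers of a number field $K_0$ and satisfy $g(1)+\dots+g(q)=0$. In particular $L(1,g)$ converges. For $u\geq0$ put
\[
G(y)=\sum_{m\geq1}g(m)y^m\,,\qquad G_u(y)=\sum_{m\geq1}g(m)\binom mu y^m=\frac{y^u}{u!}G^{(u)}(y)\,.
\]
The function $G$ is the quotient of a polynomial of degree less than $q$ with integral coefficients by $1+y+\dots+y^{q-1}$. It has at least one pole, and all of its poles are simple and lie at $q$-th roots of unity different from $1$. The function $G_u$ has the same poles, with exact order $u+1$, and it is holomorphic at $\infty$. Moreover $q^{u+1}G_u(1)$ is an integer of $K_0$ of house at most $c_0^{u+1}$, where $c_0$ depends only on $g$.

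Let $s\in\N$, let $M\in\N$ be coprime to $q$, and let $r$ be the number of divisors of $M$. For $n\in\N$ we set
\[
Q=qM\,,\qquad a=Q^9s\,,\qquad R=10^5Q^2\,,\qquad \nu=Qn\,.
\]
We always assume that $Q$ exceeds a sufficiently large constant \emph{which depends only on $g$}, and that $n$ is sufficiently large in terms of all the other parameters. The symbols $O$ and $o$ refer to $n\to\infty$.

\subsection{Integrals along rays}

For a polynomial $p(x)=\sum_l p_lx^l$ let $Sp=(p(x)-p(0))/x$, so that $(S^lp)(0)=p_l$. Put
\[
\delta=\gcd\big(\lcm(1,\dots,2\nu)^{2a},\,(2\nu)!\big)\,.
\]

\begin{lemma}\label{lem:denom}
\begin{enumerate}[i)]
\item Let $p(x)=\binom{x+b}{u}$ with integers $0\leq b,u<2\nu$, and let $0\leq l\leq 2a$. Then
\[
S^lp=\sum_{0\leq m<2\nu}\beta_m\binom xm\qquad\text{with}\quad \delta\beta_m\in\Z\,,\quad|\beta_m|\leq e^{8\nu}\,.
\]
In particular $\delta p_l\in\Z$ and $|p_l|\leq e^{8\nu}$.
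\item We have $\delta\leq a^{2\nu}e^{6\nu}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $m\geq 1$ we have $S\binom xm=\frac1m\binom{x-1}{m-1}$. Hence $\lcm(1,\dots,2\nu)S$ preserves the integer-valued polynomials of degree less than $2\nu$. On the other hand $(2\nu)!\,S^lp\in\Z[x]$. Therefore $\delta S^lp$ is integer-valued, which means that $\delta\beta_m\in\Z$.

On the circle $|x|=4\nu$ we have $|p(x)|\leq(6\nu)^u/u!\leq e^{6\nu}$. This gives $|p_j|\leq e^{6\nu}(4\nu)^{-j}$ for all $j$, and so $|S^lp(x)|\leq2e^{6\nu}$ for $|x|\leq2\nu$. Since $\beta_m$ is the $m$-th finite difference of $S^lp$ at $0$, we get $|\beta_m|\leq2^{m+1}e^{6\nu}\leq e^{8\nu}$.

For ii) we use the first argument of the $\gcd$ at the primes $\ell\leq\nu/a$ and the second one at the other primes. By the prime number theorem
\[
\log\delta\leq\sum_{\ell\leq\nu/a}2a\log(2\nu)+\sum_{\nu/a<\ell\leq2\nu}\frac{2\nu\log\ell}{\ell-1}=2\nu\big(1+\log(2a)+o(1)\big)\,.\qedhere
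\]
\end{proof}

For $d\in\N$ and $H\in\CC[x,t]$ define
\[
\phi_{d,H}(t)=\sum_{m\geq1}g(m)H(m,t)e^{-dmt}\qquad(\re t>0)\,.
\]
This is a linear combination of the functions $t^kG_u(e^{-dt})$. It therefore extends to a meromorphic function on $\CC$ which is holomorphic at the points of $\xi\Z$. We also need the operator $\Theta_d=\exp(d^{-1}\partial_x\partial_t)$ on $\CC[x,t]$. It commutes with translations of $x$ and $t$, and it satisfies
\begin{equation}\label{eq:comm}
\Theta_d(tH)=(t+d^{-1}\partial_x)\,\Theta_dH\,.
\end{equation}

\begin{lemma}\label{lem:ray}
For all $H\in\CC[x,t]$ we have
\[
\int_0^\infty\phi_{d,H}(t)\,dt=\ell_{d,0}(H)+\sum_{w\geq1}\ell_{d,w}(H)\,L(w,g)\,,
\]
where the linear forms $\ell_{d,w}$ are given on $H=p(x)t^k$, with $S^{k+1}p=\sum_m\beta_m\binom xm$, by
\[
\ell_{d,0}(H)=\frac{k!}{d^{k+1}}\sum_m\beta_mG_m(1)\,,\qquad \ell_{d,w}(H)=\frac{k!}{d^{k+1}}\,p_{k+1-w}\quad(1\leq w\leq k+1)
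\]
and $\ell_{d,w}(H)=0$ for $w>k+1$. Moreover, for all $H$ and all $w\geq1$,
\begin{equation}\label{eq:coeff}
\ell_{d,w}(H)=d^{-w}\,(\partial_t^{w-1}\Theta_dH)(0,0)\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $H=p(x)t^k$ and $\varrho(y)=\sum_mg(m)p(m)y^m$. For $0<y<1$ termwise integration gives
\[
\int_0^\infty\varrho(ye^{-dt})\,t^k\,dt=\frac{k!}{d^{k+1}}\sum_{m\geq1}g(m)\Big((S^{k+1}p)(m)+\sum_{w=1}^{k+1}\frac{p_{k+1-w}}{m^w}\Big)y^m\,.
\]
Now let $y\to1$. On the left we can use dominated convergence, since the rational function $\varrho(y)/y$ is bounded on $[0,1]$. On the right we use Abel's theorem. Equation \eqref{eq:coeff} follows from $(\Theta_dH)(0,t)=\sum_lp_l\,d^{-l}\partial_t^l\,t^k$.
\end{proof}

\begin{example}
For $g(m)=(-1)^{m-1}$ we have $G(y)=y/(1+y)$. The choice $d=1$ and $H=-\binom x2t^2$ gives
\[
\int_0^\infty\frac{t^2e^{-2t}}{(1+e^{-t})^3}\,dt=L(2,g)-L(1,g)=\frac{\pi^2}{12}-\log2\,.
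\]
\end{example}

\subsection{Auxiliary functions}

Let $\zz=(z_{d,u,k,v})$ be a vector of integers, indexed by
\[
d\mid M\,,\qquad\nu\leq u<2\nu\,,\qquad0\leq k,v<a\,.
\]
It has $ra^2\nu$ entries. We attach to it the polynomials and the functions
\[
P_d(x,t)=\sum_{u,k,v}z_{d,u,k,v}\,\xi^v\binom xu t^k\,,\qquad
\Phi(t)=\sum_{d\mid M}\phi_{d,P_d}(t)=\sum_{d,u,k,v}z_{d,u,k,v}\,\xi^v\,t^k\,G_u(e^{-dt})
\]
and
\[
F(t)=\Pi(e^{-t})^{2\nu}\,\Phi(t)\,,\qquad\text{where }\ \Pi(y)=1+y+\dots+y^{Q-1}\,.
\]
The poles of $G_u(y^d)$ are zeros of $\Pi$ and have order at most $2\nu$. Hence $\Pi(y)^{2\nu}G_u(y^d)$ is a polynomial of degree less than $2Q\nu$. In particular $F$ is entire and
\begin{equation}\label{eq:ode}
\prod_{m=0}^{2Q\nu-1}(\partial_t+m)^a\,F=0\,.
\end{equation}

\begin{lemma}\label{lem:indep}
If $\zz\neq0$, then $F\neq0$.
\end{lemma}
\begin{proof}
The number $\xi$ is transcendental, and the function $t$ is transcendental over $\CC(e^{-t})$. So it suffices to show that the functions $G_u(y^d)$ are linearly independent over $\CC$. In a non-trivial relation take the largest $d$ which occurs, and the largest $u$ which occurs together with this $d$. Since $\gcd(d,q)=1$, there is a product $y_0$ of a primitive $d$-th root of unity and a $q$-th root of unity such that $y_0^d$ is a pole of $G$. Then $G_u(y^d)$ has a pole of order $u+1$ at $y_0$, and the other terms with the same $d$ have poles of lower order. For $d'<d$ we have $y_0^{d'q}\neq1$, so the terms belonging to $d'$ are holomorphic at $y_0$. This is a contradiction.
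\end{proof}

For $\kappa\in\Z$ let $\Gamma_\kappa$ be the semicircle from $\xi\kappa$ to $\xi(\kappa+1)$ in the half-plane $\re t\geq0$. Its distance from $(\xi/Q)\Z\setminus\xi\Z$ is at least $2\pi/Q$. Therefore each factor of $\Pi(e^{-t})=\prod_{b=1}^{Q-1}(1-e^{\xi b/Q-t})$ has absolute value at least $c/Q$ on $\Gamma_\kappa$, with an absolute constant $c>0$. As $Q$ is large, we obtain
\begin{equation}\label{eq:phiF}
|\Phi(t)|\leq e^{2Q^2\nu}\,|F(t)|\qquad(t\in\Gamma_\kappa)\,.
\end{equation}
The numbers we will be interested in are
\begin{equation}\label{eq:I}
I(\kappa,j,h)=\int_{\Gamma_\kappa}\Phi(t)\,t^h\,e^{Qjt}\,dt\qquad(-R\leq\kappa<R\,,\ \ 0\leq j<n\,,\ \ 0\leq h<a)\,.
\end{equation}
We call $\zz$ \emph{admissible} if it has the following two properties.
\begin{enumerate}[i)]
\item All entries of $\zz$ have absolute value at most $a^\nu$.
\item For all $d\mid M$ and all integers $\kappa$ with $|\kappa|\leq R$, the polynomial $\Theta_dP_d$ is divisible by $(t-\xi\kappa)^s$.
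\end{enumerate}
The second property removes the first $s$ of the $L$-values from the integrals \eqref{eq:I}.

\begin{prop}\label{prop:arith}
If $\zz$ is admissible, then each of the integrals \eqref{eq:I} satisfies
\[
\delta\,q^{2\nu}M^{2a}\,I(\kappa,j,h)=B_0(\xi)+\sum_{s<w<2a}B_w(\xi)\,L(w,g)\,,
\]
where the $B_w$ are polynomials of degree less than $3a$ whose coefficients are integers of $K_0$ of house at most $a^{4\nu}$.
\end{prop}
\begin{proof}
For $u\geq \nu$ the function $G_u(y^d)$ vanishes at $y=0$ to order at least $\nu$, and $Qj<\nu$. Thus the integrand in \eqref{eq:I} decays exponentially as $\re t\to+\infty$ in horizontal strips. Cauchy's theorem gives $I(\kappa,j,h)=J_\kappa-J_{\kappa+1}$ with
\[
J_\kappa=\int_0^\infty\Phi(t+\xi\kappa)\,(t+\xi\kappa)^h\,e^{Qjt}\,dt\,.
\]
For $d\mid M$ the number $b_d=Qj/d$ is a multiple of $q$ with $0\leq b_d<\nu$, and $P_d(m,t)=0$ for $0\leq m<\nu$. Replacing $m$ by $m+b_d$ in the series for $\phi_{d,P_d}$ we therefore get
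\[
J_\kappa=\sum_{d\mid M}\int_0^\infty\phi_{d,H_d}(t)\,dt\,,\qquad H_d(x,t)=(t+\xi\kappa)^h\,P_d(x+b_d,t+\xi\kappa)\,.
\]
By \eqref{eq:comm} the polynomial $\Theta_d(t^hP_d)=(t+d^{-1}\partial_x)^h\Theta_dP_d$ is divisible by $(t-\xi\kappa)^s$. Hence $\Theta_dH_d$ is divisible by $t^s$, and \eqref{eq:coeff} shows that $\ell_{d,w}(H_d)=0$ for $1\leq w\leq s$.

The polynomial $H_d$ is a linear combination of $O(\nu)$ terms $\xi^{v}\binom{x+b_d}{u}t^{k}$ with $v<3a$ and $k\leq2a-2$, and the coefficients are integers of size $O(a^\nu)$. Lemmas \ref{lem:denom} and \ref{lem:ray} now give an expression of the required form with integral coefficients. Their house is $O(a^{3\nu}c_1^\nu)$, where $c_1$ depends only on $g$. This is at most $a^{4\nu}$, because $a\geq Q$ is large.
\end{proof}

\section{Exponential polynomials}\label{sec:exp}

In this section we show that the integrals \eqref{eq:I} can be made very small without all being zero. More precisely we will prove the following.

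\begin{thm}\label{thm:small}
Let $\lambda\in\N$ with $3\lambda^2\leq r$. Then there is an admissible $\zz$ for which one of the integrals \eqref{eq:I} satisfies
\[
0<|I(\kappa,j,h)|\leq a^{-\lambda a\nu/6}\,.
\]
\end{thm}

\subsection{Growth and approximation}

For complex numbers $\omega_1,\dots,\omega_N$ of absolute value at most $\Omega$, let $\mathcal E$ be the space of entire functions which are annihilated by $(\partial_t-\omega_1)\cdots(\partial_t-\omega_N)$. This space is invariant under translations. Part i) of the next lemma is due to Tijdeman \cite{T}. We include the proof since it gives part ii) at the same time.

\begin{lemma}\label{lem:newton}
Let $\Psi$ be an entire function with $|\Psi(t)|\leq1$ for $|t|\leq\rho$.
\begin{enumerate}[i)]
\item If $\Psi\in\mathcal E$, then for all $t\in\CC$
\[
|\Psi(t)|\leq e^{\Omega(\rho+|t|)}\sum_{0\leq k<N}\Big(\frac{|t|}{\rho}\Big)^k\,.
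\]
\item In general there is an $E\in\mathcal E$ such that for $|t|<\rho$
\[
|\Psi(t)-E(t)|\leq e^{\Omega(\rho+|t|)}\sum_{k\geq N}\Big(\frac{|t|}{\rho}\Big)^k\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\omega_k=0$ for $k>N$ and $W_k(x)=(x-\omega_1)\cdots(x-\omega_k)$. Newton's interpolation formula reads $x^j=\sum_{k\leq j}h_{j-k}(\omega_1,\dots,\omega_{k+1})W_k(x)$, where $h_m$ denotes the complete symmetric polynomial. It gives the identity of formal power series
\[
\Psi(t)=\sum_{k\geq0}\big(W_k(\partial_t)\Psi\big)(0)\,E_k(t)\,,\qquad E_k(t)=\sum_{m\geq0}h_m(\omega_1,\dots,\omega_{k+1})\frac{t^{k+m}}{(k+m)!}\,.
\]
From $|h_m(\omega_1,\dots,\omega_{k+1})|\leq\binom{k+m}{m}\Omega^m$ and Cauchy's inequalities we obtain
\[
|E_k(t)|\leq\frac{|t|^k}{k!}e^{\Omega|t|}\,,\qquad\big|\big(W_k(\partial_t)\Psi\big)(0)\big|\leq\sum_{m=0}^k\binom km\Omega^m\frac{(k-m)!}{\rho^{k-m}}\leq\frac{k!}{\rho^k}e^{\Omega\rho}\,.
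\]
So the series converges to $\Psi$ for $|t|<\rho$. The function $E_k$ is the divided difference of $x\mapsto e^{xt}$ at $\omega_1,\dots,\omega_{k+1}$, and hence it lies in $\mathcal E$ for $k<N$. Taking for $E$ the sum of the first $N$ terms proves ii). If $\Psi\in\mathcal E$, then the remaining terms vanish, which proves i).
\end{proof}

Next we show that every long segment of the imaginary axis contains a point around which an element of $\mathcal E$ grows slowly.

\begin{lemma}\label{lem:flat}
Let $\Psi\in\mathcal E$ be non-zero and let $\rho>0$ satisfy $\Omega\rho\leq N$. Then there is a $t_0\in i\R$ with $|t_0|<5\rho$ and $\Psi(t_0)\neq0$ such that
\[
|\Psi(t_0+t)|\leq e^{28N|t|/\rho}\,|\Psi(t_0)|\qquad(|t|\leq\rho)\,.
\]
\end{lemma}
\begin{proof}
After rescaling we may assume that $\rho=1$, $\Omega\leq N$ and $\max_{|t|\leq1}|\Psi(t)|=1$. By Lemma \ref{lem:newton} i) we have $|\Psi(t)|\leq e^{N(1+|t|)}(1+|t|)^N\leq e^{N(1+2|t|)}$. The function $U(t)=\Psi(t)e^{Nt^2}$ therefore satisfies
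\begin{equation}\label{eq:gauss}
\frac1N\log|U(\sigma+i\tau)|\leq(1+|\sigma|)^2+1-(|\tau|-1)^2\qquad(\sigma,\tau\in\R)\,.
\end{equation}
By the three lines theorem $\mu(\sigma)=N^{-1}\log\sup_\tau|U(\sigma+i\tau)|$ is convex, and \eqref{eq:gauss} gives $\mu(\pm1)\leq5$ and $\mu(\pm2)\leq10$. At some point of the closed unit disc we have $|U|\geq e^{-N}$. Hence $\mu(\varepsilon)\geq-1$ for some $\varepsilon\in\{\pm1\}$, and
\[
\mu(0)\geq2\mu(\varepsilon)-\mu(2\varepsilon)\geq-12\,.
\]
Let $t_0$ be a point where $|U|$ takes its maximum on $i\R$. Then \eqref{eq:gauss} implies $(|t_0|-1)^2\leq14$, so that $|t_0|<5$. By convexity we have $\mu(\sigma)\leq\mu(0)+17|\sigma|$ for $|\sigma|\leq1$. For $|t|\leq1$ this yields
\[
|\Psi(t_0+t)|\leq e^{17N|t|}\,\big|e^{-N(2t_0t+t^2)}\big|\,|\Psi(t_0)|\leq e^{28N|t|}\,|\Psi(t_0)|\,.\qedhere
\]
\end{proof}

\subsection{Non-vanishing}

\begin{prop}\label{prop:nonzero}
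If $\zz\neq0$, then at least one of the integrals \eqref{eq:I} is non-zero.
\end{prop}
\begin{proof}
By \eqref{eq:ode} and Lemma \ref{lem:indep} we can apply Lemma \ref{lem:flat} to $F$ with
\[
N=2Q\nu a=2Q^2an\,,\qquad\Omega=2Q\nu\,,\qquad\rho=R\leq a\,.
\]
Let $t_0$ be the resulting point. For the rest of the proof we divide $\Phi$ and $F$ by $F(t_0)$, so that $F(t_0)=1$. Since $R=10^5Q^2$, we have
\begin{equation}\label{eq:flat}
|F(t)|\leq e^{an/10}\qquad(|t-t_0|\leq100)\,.
\end{equation}
Choose $\kappa$ such that $t_0$ lies on the segment $[\xi\kappa,\xi(\kappa+1)]$. Then $-R\leq\kappa<R$, and $|t-t_0|\leq2\pi$ on $\Gamma_\kappa$. Assume that $I(\kappa,j,h)=0$ for all $j$ and $h$.

Consider the entire function
\[
\Psi(t)=\Pi(e^{-t})^{2\nu}\,\overline{F(-\bar t\,)}\,.
\]
The product $\Phi(t)\Psi(t)=F(t)\overline{F(-\bar t\,)}$ is entire, and it equals $|F(t)|^2$ on $i\R$. By \eqref{eq:flat} and Cauchy's inequality we have $|F'(t)|\leq e^{an/10}$ for $|t-t_0|\leq1$, and hence $|F(t)|\geq\frac12$ for $|t-t_0|\leq\frac12e^{-an/10}$. Moving the path of integration onto the imaginary axis we get
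\begin{equation}\label{eq:lower}
\Big|\int_{\Gamma_\kappa}\Phi(t)\Psi(t)\,dt\Big|=\int_{2\pi\kappa}^{2\pi(\kappa+1)}|F(i\tau)|^2\,d\tau\geq\frac18\,e^{-an/10}\,.
\end{equation}

The disc $|t-t_0|\leq100$ is stable under $t\mapsto-\bar t$, and on it we have $|\Pi(e^{-t})|\leq Qe^{100Q}\leq e^{Q^2}$. Therefore $|\Psi|\leq e^{2Q^2\nu+an/10}$ on this disc. We apply Lemma \ref{lem:newton} ii), with centre $t_0$ and $\rho=100$, to the space spanned by the functions $t^he^{Qjt}$ with $0\leq j<n$ and $0\leq h<a$. For this space we can take $N=an$ and $\Omega=\nu$. Since $2\pi/100<e^{-2}$, it contains a function $E$ with
\[
|\Psi(t)-E(t)|\leq2\,e^{2Q^2\nu+an/10}\,e^{107\nu}\,e^{-2an}\qquad(t\in\Gamma_\kappa)\,.
\]
By assumption $\int_{\Gamma_\kappa}\Phi E\,dt=0$. Using \eqref{eq:phiF} and \eqref{eq:flat} we conclude that
\[
\Big|\int_{\Gamma_\kappa}\Phi(t)\Psi(t)\,dt\Big|\leq2\pi^2\exp\Big((4Q^2+107)Qn+\frac{an}{5}-2an\Big)\leq e^{-an}\,,
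\]
where the last step holds because $(4Q^2+107)Q\leq a/2$. This contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Small auxiliary functions}

\begin{lemma}\label{lem:size}
If all entries of $\zz$ have absolute value at most $a^\nu$, then the Taylor coefficients of $F(t)=\sum_mF_mt^m$ satisfy $|F_m|\leq e^{a\nu}a^{-m/2}$.
\end{lemma}
\begin{proof}
For $|y|\leq\frac12$ we have $|\Pi(y)|\leq2$ and $|G_u(y^d)|\leq\max|g|\sum_m\binom mu2^{-m}\leq2\max|g|$. Since $\Pi(y)^{2\nu}G_u(y^d)$ is a polynomial of degree less than $2Q\nu$, the maximum principle shows that for all $y\in\CC$
\[
\big|\Pi(y)^{2\nu}G_u(y^d)\big|\leq2\max|g|\cdot4^\nu\max(1,2|y|)^{2Q\nu}\,.
\]
For $|t|\leq\sqrt a$ we obtain
\[
\log|F(t)|\leq\nu\big(\log a+\log4+2Q(\sqrt a+1)+o(1)\big)\leq a\nu\,,
\]
and the claim follows from Cauchy's inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We apply the box principle to the vectors $\zz$ with entries in $\{0,1,\dots,a^\nu\}$. There are more than $a^{ra^2\nu^2}$ of them.

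Since $\Theta_dP_d$ has degree less than $2\nu$ in $x$, the second condition for admissibility is equivalent to
\[
(\partial_t^w\Theta_dP_d)(b,\xi\kappa)=0\qquad(d\mid M\,,\ \ |\kappa|\leq R\,,\ \ 0\leq w<s\,,\ \ 0\leq b<2\nu)\,.
\]
Each left-hand side is a combination of $1,\xi,\dots,\xi^{2a-1}$ whose coefficients are rational linear forms in $\zz$. Altogether we get at most $12rRsa\nu$ linear forms. After multiplication by $\delta M^a$ they have integer coefficients of size $O(a^{2\nu}e^{14\nu})$, by Lemma \ref{lem:denom}. So each of them takes at most $a^{4\nu}$ values on our set of vectors. As $192Rs\leq a$, the number of possibilities for all of these values together is at most
\[
a^{48rRsa\nu^2}\leq a^{\frac14ra^2\nu^2}\,.
\]

Now put $T=\lambda a\nu$. By Lemma \ref{lem:size} the coefficients $F_0,\dots,F_{T-1}$, which depend linearly on $\zz$, lie in the disc of radius $e^{a\nu}$ around $0$. This disc can be covered by at most $(4e^{a\nu}a^{T/2}+1)^2\leq a^{2T}$ squares of side $\frac12a^{-T/2}$. The number of possibilities for the $T$ squares containing these coefficients is thus at most
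\[
a^{2T^2}=a^{2\lambda^2a^2\nu^2}\leq a^{\frac23ra^2\nu^2}\,.
\]
Because $\frac14+\frac23<1$, two different vectors give the same values and the same squares. Their difference is a non-zero admissible vector $\zz$ with $|F_m|\leq a^{-T/2}$ for $m<T$. Using Lemma \ref{lem:size} for $m\geq T$ we find for $|t|\leq a^{1/4}$ that
\[
|F(t)|\leq a^{-T/2}\sum_{m<T}a^{m/4}+e^{a\nu}\sum_{m\geq T}a^{-m/4}\leq3e^{a\nu}a^{-T/4}\leq a^{-T/5}\,.
\]
On the paths in \eqref{eq:I} we have $|t|\leq2\pi R\leq a^{1/4}$ and $0\leq\re t\leq\pi$. By \eqref{eq:phiF} all the integrals therefore satisfy
\[
|I(\kappa,j,h)|\leq\pi^2\,a^{a/4}\,e^{(2Q^2+\pi)\nu}\,a^{-T/5}\leq a^{-T/6}\,,
\]
and by Proposition \ref{prop:nonzero} one of them is non-zero.
\end{proof}

\section{Powers of $\pi$}

For a number field $K$ and $N\geq0$ we write
\[
K[\pi^{\pm1}]_{N}=\sum_{|j|\leq N}K\pi^j
\]
for the space of Laurent polynomials in $\pi$ of degree at most $N$.

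\begin{thm}\label{thm:main}
Let $f$ be a non-zero periodic function on $\N$ with algebraic values. There is a constant $c>0$, depending only on $f$, with the following property. Let $A,D\in\N$ and put
\[
C=\exp\big(c\,\log(16AD)\,\log\log(16AD)\big)\,.
\]
Then for every $s\in\N$ and every number field $K$ of degree at most $D$ which contains the values of $f$, there is an integer $k$ with
\[
s<k\leq Cs\qquad\text{and}\qquad L(k,f)\notin K[\pi^{\pm1}]_{Ak}\,.
\]
\end{thm}

We will use Gelfond's criterion \cite{G} in the following form, which is due to Davenport and Schmidt. The height of a polynomial is the largest absolute value of its coefficients.

\begin{lemma}[{\cite[Theorem 2b]{DS}}]\label{lem:DS}
Let $\theta$ be a transcendental real number and let $N\in\N$. Then there are arbitrarily large $X$ for which no non-zero $P\in\Z[Y]$ of degree at most $N$ and height at most $X$ satisfies $|P(\theta)|\leq X^{-2N}$.
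\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that the values of $f$ are algebraic integers. Let $K_0$ be the field they generate. Put $g(m)=f(m)$ for odd $m$ and $g(m)=f(m)-2f(m/2)$ for even $m$. The function $g$ is periodic, say of period $q$, and its sum over a period is zero. It is non-zero at the smallest $m$ with $f(m)\neq0$. For $k\geq2$ we have
\[
L(k,g)=(1-2^{1-k})\,L(k,f)\,.
\]

Let $\lambda=2000AD^2$. Let $M$ be the product of the first $\omega$ primes which do not divide $q$, where $\omega$ is minimal such that $r=2^\omega\geq3\lambda^2$ and such that $Q=qM$ is as large as required in Section \ref{sec:not}. Up to factors depending only on $f$, the number $\omega$ is bounded by $\log(16AD)$, and by Chebyshev's estimates $\log Q$ is bounded by $\omega\log\omega$. Hence $2Q^9\leq C$ for a suitable $c$, and then $2a\leq Cs$.

Assume that the conclusion is false. Then for $s<w<2a$ the number $\pi^{2Aa}L(w,g)$ is a polynomial in $\pi$ of degree at most $4Aa$ with coefficients in $K$. Let $b\in\N$ be a common denominator of all these coefficients. It does not depend on $n$.

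For each large $n$ let $I_n$ be an integral as in Theorem \ref{thm:small}. Proposition \ref{prop:arith} shows that
\[
b\,\pi^{2Aa}\,\delta\,q^{2\nu}M^{2a}\,I_n=V_n(\pi)\,,
\]
where $V_n$ is a polynomial of degree at most $7Aa$ whose coefficients are integers of $K(i)$ of house $O(a^{4\nu})$. It is non-zero because $I_n\neq0$. Let $P_n\in\Z[Y]$ be the product of the images of $V_n$ under the embeddings of $K(i)$ into $\CC$, of which there are at most $2D$. Then $P_n$ is non-zero and has degree at most $N=14ADa$. Its height is $O(a^{8D\nu})$, and $|P_n(\pi)|=O(a^{8D\nu}|I_n|)$.

Put $X_n=a^{9D\nu}$. For large $n$ the height of $P_n$ is at most $X_n$, and
\[
|P_n(\pi)|\leq X_n\,a^{-\lambda a\nu/6}=X_n^{\,1-\lambda a/(54D)}\leq X_n^{-30ADa}\,.
\]
Since $\log X_{n+1}/\log X_n\to1$ and $2N=28ADa$, the right-hand side is at most $X_{n+1}^{-2N}$ for large $n$. Every large $X$ lies in some interval $[X_n,X_{n+1}]$, and then $P_n$ has height at most $X$ and satisfies $|P_n(\pi)|\leq X^{-2N}$. As $\pi$ is transcendental, this contradicts Lemma \ref{lem:DS}.
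\end{proof}

For $f=1$ the integer $k$ in Theorem \ref{thm:main} has to be odd because of \eqref{eq:euler}. This gives the following results.

\begin{cor}\label{cor:zeta}
There are absolute constants $C,c'>0$ for which the following statements hold.
\begin{enumerate}[i)]
\item For every $s\geq1$ there is an odd $k$ with $s<k\leq Cs$ such that $\zeta(k)/\pi^k$ is irrational.
\item For every $s\geq1$ and every imaginary quadratic field $E$ there is an odd $k$ with $s<k\leq Cs$ such that the Dedekind zeta value $\zeta_E(k)$ is irrational.
\item For infinitely many odd $k$ the number $\zeta(k)$ is not a Laurent polynomial in $\pi$ over $\Q$ of degree at most $k\exp(c'\log k/\log\log k)$.
\end{enumerate}
\end{cor}
\begin{proof}
Replacing $s$ by its integer part we may assume that $s\in\N$. For i) take $K=\Q$ and $A=1$.

For ii) let $\Delta$ be the discriminant of $E$ and $\chi$ its quadratic character. For odd $k\geq3$ we have $\zeta_E(k)=\zeta(k)L(k,\chi)$ and $L(k,\chi)\in\Q^\times\sqrt{|\Delta|}\,\pi^k$. If $\zeta_E(k)$ is rational, then $\zeta(k)\in K\pi^{-k}$ with $K=\Q(\sqrt{|\Delta|})$. So the claim follows from the case $A=1$, $D=2$.

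For iii) take $K=\Q$ and $s=A$, and let $A\to\infty$. The resulting $k$ satisfies $k>A$, and $\log k$ is at most a constant times $\log A\,\log\log A$. Therefore $\log A\geq c'\log k/\log\log k$ for a suitable $c'>0$.
\end{proof}

\begin{cor}\label{cor:dirichlet}
Let $\chi$ be a Dirichlet character and let $K$ be a number field. There is a constant $C$ such that for every $s\geq1$ there is a $k$ with $s<k\leq Cs$ and $\chi(-1)\neq(-1)^k$ for which $L(k,\chi)/\pi^k\notin K$.
\end{cor}
\begin{proof}
Let $m$ be the modulus of $\chi$. We enlarge $K$ so that it contains the values of $\chi$ and the $4m$-th roots of unity. Then $L(k,\chi)\in K\pi^k$ for all $k\geq2$ with $\chi(-1)=(-1)^k$. Hence the integer $k$ given by Theorem \ref{thm:main} has the other parity.
\end{proof}

\begin{example}
The two series in the introduction are the cases $\chi=\chi_{-4}$ of Corollary \ref{cor:dirichlet} and $E=\Q(i)$ of Corollary \ref{cor:zeta} ii), since the second series equals $4\zeta_{\Q(i)}(k)$. If $f$ is the characteristic function of a residue class, then Theorem \ref{thm:main} gives a result on Hurwitz zeta values: for each rational $0<x\leq1$ there is a $C$ such that every interval $(s,Cs]$ contains a $k$ for which $\zeta(k,x)/\pi^k$ is irrational.
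\end{example}

\section{Limitations and further questions}

We close with some comments on the proof and on what it leaves open.\\

{\bf The role of the divisors:} The polynomials $P_n$ have degree of order $a$ and logarithmic height of order $\nu\log a$. To contradict Lemma \ref{lem:DS} we therefore need integrals of size $a^{-\lambda a\nu/6}$ with a large $\lambda$. This requires about $\lambda^2a^2\nu$ unknowns, while each divisor of $M$ supplies $a^2\nu$ of them. The divisors do not increase the bound for the height in Proposition \ref{prop:arith}. Their cost appears in the number $2R$ of paths, and thus in the constant $C$.\\

{\bf Shorter intervals:} The constant $C$ in \eqref{eq:intro} is effectively computable, but it is very large and we have not tried to optimize it. The values $L(1,g),\dots,L(s,g)$ have to be removed separately at each of the $2R+1$ endpoints, which forces $a$ to be larger than $Rs$. For this reason our proof does not give $C=1+\varepsilon$, and it does not allow us to restrict $k$ to an arithmetic progression of odd integers.\\

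{\bf Single values and transcendence:} Theorem \ref{thm:main} does not decide whether a given quotient, such as $\zeta(3)/\pi^3$, is irrational. It also does not exclude that all the quotients $\zeta(k)/\pi^k$ are algebraic. In that case it shows, uniformly in $s$, that for large $\Lambda$ the quotients with $s<k\leq\Lambda s$ generate a field of degree at least $\exp(c''\log\Lambda/\log\log\Lambda)$, with an absolute constant $c''>0$.

\begin{thebibliography}{FLSZ}

\bibitem[A]{A} R.~Ap\'ery, \emph{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$}, Ast\'erisque \textbf{61} (1979), 11--13.

\bibitem[BR]{BR} K.~Ball and T.~Rivoal, \emph{Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. \textbf{146} (2001), 193--207.

\bibitem[DS]{DS} H.~Davenport and W.~M.~Schmidt, \emph{Approximation to real numbers by algebraic integers}, Acta Arith. \textbf{15} (1969), 393--416.

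\bibitem[F1]{F1} S.~Fischler, \emph{Irrationality of values of $L$-functions of Dirichlet characters}, J. London Math. Soc. \textbf{101} (2020), 857--876.

\bibitem[F2]{F2} S.~Fischler, \emph{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.

\bibitem[FLSZ]{FLSZ} S.~Fischler, L.~Lai, J.~Sprang and W.~Zudilin, \emph{Many more odd zeta values are irrational}, arXiv:2611.16156.

\bibitem[FSZ]{FSZ} S.~Fischler, J.~Sprang and W.~Zudilin, \emph{Many odd zeta values are irrational}, Compos. Math. \textbf{155} (2019), 938--952.

\bibitem[G]{G} A.~O.~Gelfond, \emph{Transcendental and algebraic numbers}, Dover, New York, 1960.

\bibitem[LY]{LY} L.~Lai and P.~Yu, \emph{A note on the number of irrational odd zeta values}, Compos. Math. \textbf{156} (2020), 1699--1717.

\bibitem[RZ]{RZ} T.~Rivoal and W.~Zudilin, \emph{Diophantine properties of numbers related to Catalan's constant}, Math. Ann. \textbf{326} (2003), 705--721.

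\bibitem[T]{T} R.~Tijdeman, \emph{On the number of zeros of general exponential polynomials}, Indag. Math. \textbf{33} (1971), 1--7.

\bibitem[Z]{Z} W.~Zudilin, \emph{Irrationality of values of the Riemann zeta function}, Izv. Math. \textbf{66} (2002), 489--542.

\end{thebibliography}

\end{document}
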